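\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title{L-spaces and zero-surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cptwo}{\overline{\mathbb{CP}}{}^2}
\newcommand{\hfhat}{\widehat{\mathit{HF}}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{abstract}
Baldwin and Sivek proved that the 0-trace detects every L-space knot, and asked whether its boundary already does. We prove that it does whenever the knot also has a positive L-space surgery in mod 2 framed instanton homology. In particular, 0 is a characterizing slope for every torus knot, which was open even for $T_{2,5}$, as well as for every algebraic knot and every knot with a lens space or quasi-alternating surgery. The proof plays the integrality of instanton cobordism maps against the factor of $\frac12$ in the blow-up formula. For the remaining L-space knots, it reduces the question to showing that one explicit class is not divisible by 2.
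\end{abstract}

\maketitle

\section{Introduction}

A rational number $r$ is a \emph{characterizing slope} for a knot $K\subset S^3$ if
\[S^3_r(J)\cong S^3_r(K)\]
forces $J=K$. The $0$-surgery on $K$ is the boundary of the \emph{$0$-trace} $X_0(K)$, so it is weaker to ask that this $4$-manifold determine $K$. Baldwin and Sivek \cite[Theorem~1.2]{bs-traces} proved that it does whenever $K$ is an \emph{L-space knot}, which means that $\dim\hfhat(S^3_r(K))=|H_1(S^3_r(K))|$ for some $r>0$. This paper is about their question \cite[Question~1.7]{bs-traces} of whether the $4$-manifold is really needed:

\begin{question}\label{ques:main}
If $K$ is an L-space knot and $S^3_0(J)\cong S^3_0(K)$, must $J=K$?
\end{question}

Few knots are known to be characterized by their $0$-surgeries. Gabai \cite{gabai} proved this for the unknot, the trefoils and the figure eight, Baldwin and Sivek \cite{bs-zero} for nearly fibered knots of genus one, and most recently Merz and Santoro \cite{merz-santoro} for untwisted, and most twisted, Whitehead doubles. All of these have genus at most one. We know of no earlier example of higher genus, and the case of $T_{2,5}$ is singled out as open in \cite{bs-traces}.

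Our main result strengthens the theorem of Baldwin and Sivek from traces to surgeries for the best known families of L-space knots:

\begin{theorem}\label{thm:families}
Zero is a characterizing slope for every torus knot, every algebraic knot, and every knot with a lens space surgery. The same is true of every knot with a nontrivial surgery that is the branched double cover of a quasi-alternating link.
\end{theorem}

By work of Baker, Kegel and McCoy \cite{bkm}, the last condition holds for all but two of the 632 L-space knots in the SnapPy census. Theorem~\ref{thm:families} is a special case of the following, in which $I^\#$ denotes framed instanton homology and $\F=\Z/2\Z$.

\begin{theorem}\label{thm:main}
Let $K$ be an L-space knot, and suppose that for some rational $r>0$ we have
\begin{equation}\label{eq:hyp}
\dim I^\#(S^3_r(K);\F)=|H_1(S^3_r(K))|.
\end{equation}
Then $0$ is a characterizing slope for $K$.
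\end{theorem}

Knots satisfying \eqref{eq:hyp} have been studied by Li and Ye \cite{ly-dim} and by Ghosh and Miller Eismeier \cite{gme}. If \eqref{eq:hyp} holds with $\C$ in place of $\F$, then $K$ is called an \emph{instanton L-space knot}.

We prove Theorem~\ref{thm:main} in two steps. Both concern the class
\[\theta_K\in I^\#(S^3_{2g-2}(K);\Z),\qquad g=g(K),\]
which is the image of a generator of $I^\#(S^3;\Z)$ under the map induced by the $(2g-2)$-trace.

\begin{theorem}\label{thm:criterion}
Let $K$ be an L-space knot of genus at least $2$ which is also an instanton L-space knot. If $\theta_K$ is not divisible by $2$ modulo torsion, then $0$ is a characterizing slope for $K$.
\end{theorem}

\begin{theorem}\label{thm:primitive}
Let $K$ be a knot of genus at least $2$ which satisfies \eqref{eq:hyp} for some $r>0$. Then $K$ is an instanton L-space knot, and $\theta_K$ is not divisible by $2$ modulo torsion.
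\end{theorem}

Here is the idea behind Theorem~\ref{thm:criterion} when $g=2$. Suppose that $Y=S^3_0(K)\cong S^3_0(J)$. Baldwin and Sivek showed that distinct L-space knots have distinct $0$-surgeries \cite[Theorem~1.4]{bs-traces}, so the problem is to prove that $J$ is an L-space knot. The odd part of $I^\#(Y;\C)$ has a basis $z_{-2},z_0,z_2$ of eigenvectors for the action of a generator of $H_2(Y)$, whose sum is the relative invariant of $X_0(K)$. The relative invariant of $X_0(J)$ is some other combination
\[u(-2)z_{-2}+u(0)z_0+u(2)z_2,\]
and it suffices to show that all three coefficients are nonzero. After a blow-up the two traces differ by a cork twist, and we deduce from this that $u(0)=\pm1$. Next, the blow-up formula provides a cobordism from $Y$ to $S^3_2(K)$ whose induced map sends the class above to
\[\tfrac14\big(u(-2)-2u(0)+u(2)\big)\,\theta_K.\]
This class is integral, so if $\theta_K$ is not divisible by $2$ then $u(2)$ and $u(-2)$ cannot both vanish. By symmetry, neither does.

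This last step is a relative version of a phenomenon from closed $4$-manifolds. Witten's formula \cite{witten} for the Donaldson invariants contains the factor $2^{2+c_1^2-\chi_h}$, so integrality constrains the basic classes when $c_1^2$ is small compared to $\chi_h$; see \cite{mmp,fps} for related constraints. We do not use these results. Our main tool is the decomposition of instanton cobordism maps from \cite{bs-lspace}.

\subsection{Questions}
We do not answer Question~\ref{ques:main} in full, since we see no reason for every L-space knot to satisfy \eqref{eq:hyp}. However, the recent preprint \cite{iso} identifies the framed instanton and Heegaard Floer homologies of rational homology spheres. This implies that every L-space knot is an instanton L-space knot. Our proofs do not depend on that result, but together with Theorem~\ref{thm:criterion} it shows that Question~\ref{ques:main} would be settled by an affirmative answer to the following:

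\begin{question}
Is $\theta_K$ indivisible by $2$ modulo torsion for every L-space knot of genus at least $2$?
\end{question}

It is also shown in \cite{bs-traces} that positive torus knots are detected by their negative traces. Our argument needs $b_1(Y)>0$, so it leaves open the corresponding question about surgeries:

\begin{question}
Is every negative integer a characterizing slope for every positive torus knot?
\end{question}

\subsection{Conventions}
Manifolds are smooth, compact and oriented, and $\cong$ preserves orientations. Heegaard Floer homology has coefficients in $\F$. By an eigenspace we always mean a generalized eigenspace. We write $R=\Z_{(2)}$ for the ring of rational numbers with odd denominator.

\subsection{Organization}
In \S\ref{sec:traces} we recall what we need from instanton homology and compute some cobordism maps between surgeries. We prove Theorem~\ref{thm:primitive} in \S\ref{sec:torsion}, and show in \S\ref{sec:corks} that $u(0)=\pm1$. In \S\ref{sec:proofs} we deduce Theorems~\ref{thm:criterion}, \ref{thm:main} and \ref{thm:families}.

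\section{Traces and framed instanton homology}\label{sec:traces}

The goal of this section is to describe two integral maps between surgeries on a knot, and their effect on the relative invariants of its traces.

\subsection{Background}
A closed connected $3$-manifold $A$ and a multicurve $w\subset A$ form an \emph{admissible pair} if $w$ has odd intersection with some closed surface. Such a pair has an instanton homology group $I_*(A)_w$, with a relative $\Z/8\Z$ grading and an absolute $\Z/2\Z$ grading. A cobordism $W:A_0\to A_1$, together with a surface $\nu\subset W$ joining the multicurves, induces a map which is well defined up to sign. The following facts hold over any coefficient ring; see \cite{floer,dk,scaduto}, and \cite[\S\S2--4]{ly-dim} for a careful treatment of the surfaces $\nu$.
\begin{enumerate}[label=(I\arabic*)]
\item\label{i:functor} Cobordism maps respect composition up to sign. Changing $\nu$ by a cycle which is zero in $H_2(W;\F)$ changes the map by at most a sign. The degree of the map mod $2$ is
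\[\tfrac12\big(\chi(W)+\sigma(W)+b_1(A_1)-b_1(A_0)\big).\]
\item\label{i:blowup} If $\nu\subset W$, then $(W\#\cptwo,\nu)$ and $(W,\nu)$ induce the same map up to sign.
\item\label{i:triangle} Consider a \emph{triad}, meaning three Dehn fillings of a manifold $N$ along slopes of pairwise distance one. Equip each with a fixed multicurve $w\subset N$, and in any one of the three add the core of the filling torus to $w$. If all three pairs are admissible, then their instanton homologies fit into an exact triangle whose maps are induced by $2$-handle cobordisms.
\end{enumerate}
Over $\C$ there are commuting operators $\mu(\pt)$ and $\mu(\Sigma)$ for $\Sigma\in H_2(A)$, of degrees $-4$ and $-2$. Cobordism maps intertwine the operators of homologous classes. The next fact is due to Kronheimer and Mrowka \cite{km-excision}; see \cite[Lemma~2.3 and Theorem~2.4]{bs-lspace}.
\begin{enumerate}[label=(I\arabic*),start=4]
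\item\label{i:eigen} The only eigenvalues of $\mu(\pt)$ are $\pm2$, and the two eigenspaces are isomorphic as $\Z/2\Z$-graded spaces. If $\Sigma$ is a connected surface of genus $g\geq1$, then the eigenvalues of $\mu(\Sigma)$ on the $2$-eigenspace of $\mu(\pt)$ are even integers of absolute value at most $2g-2$.
\end{enumerate}

The framed instanton homology $I^\#(Y,\lambda)$ is the quotient of $I_*(Y\#T^3)_{\lambda+S^1}$ by an involution of degree $4$. It is defined over $\Z$ and is relatively $\Z/4\Z$-graded, and over $\C$ it is naturally identified with the $2$-eigenspace of $\mu(\pt)$; see \cite{scaduto}, \cite[\S2]{bs-lspace} and \cite[\S2.1]{ly-torsion}. Cobordisms carry framed arcs along which the connected sum is performed. We omit these from the notation, as we do empty multicurves and surfaces. The group $I^\#(S^3;\Z)\cong\Z$ has a generator $\one$ in even grading, and if $b_1(Y)=0$ then $\chi(I^\#(Y))=|H_1(Y)|$.

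We will use two theorems of Baldwin and Sivek.

\begin{theorem}[{\cite[Theorem~1.15]{bs-lspace}}]\label{thm:bs-lspace}
A nontrivial instanton L-space knot $K$ is fibered and strongly quasipositive, and $\dim I^\#(S^3_r(K);\C)=|H_1(S^3_r(K))|$ if and only if $r\geq2g(K)-1$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.16]{bs-lspace}}]\label{thm:decomp}
If $b_1(W)=0$, then over $\C$ the map $I^\#(W,\nu)$ is a finite sum of maps $I^\#(W,\nu;t)$. These are indexed by homomorphisms $t:H_2(W)\to\Z$ with $t(h)\equiv h\cdot h\pmod2$ for all $h$, and have the following properties.
\begin{enumerate}
\item If $h$ comes from the outgoing end, then $I^\#(W,\nu;t)$ takes values in the $t(h)$-eigenspace of $\mu(h)$.
\item If $I^\#(W,\nu;t)\neq0$, then $|t(\Sigma)|+\Sigma\cdot\Sigma\leq2g(\Sigma)-2$ for every connected surface $\Sigma\subset W$ of positive genus and positive self-intersection.
\item If $(W,\nu)=(W',\nu')\cup(W'',\nu'')$ with $b_1(W')=b_1(W'')=0$, then $I^\#(W'',\nu'';t'')\circ I^\#(W',\nu';t')$ is the sum of the $I^\#(W,\nu;t)$ over all $t$ restricting to $t'$ and $t''$.
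\item If $E\subset W\#\cptwo$ is the exceptional sphere, then $I^\#(W\#\cptwo,\nu;t)$ equals $\frac12I^\#(W,\nu;t|_W)$ when $t(E)=\pm1$, and is zero otherwise.
\item We have $I^\#(W,\nu+h;t)=(-1)^{(t(h)+h\cdot h)/2+\nu\cdot h}\,I^\#(W,\nu;t)$ for all $h\in H_2(W)$.
\end{enumerate}
\end{theorem}

\subsection{Maps between surgeries}
Fix a knot $K$ and an integer $n\geq0$. From now on we remove a ball from the $n$-trace and regard it as a cobordism $X_n=X_n(K)$ from $S^3$ to $S^3_n(K)$. Its second homology is generated by a capped-off Seifert surface $\Sigma_n$. Let
\[W_{n+1}:S^3_n(K)\to S^3_{n+1}(K)\]
be the cobordism given by a $(-1)$-framed $2$-handle along a meridian of $K$. The composite $W_{n+1}\cup\dots\cup W_{n+j}$ consists of $j$ such handles along parallel meridians, and sliding $K$ over them gives
\begin{equation}\label{eq:slide}
X_n\cup W_{n+1}\cup\dots\cup W_{n+j}\cong X_{n+j}\,\#\,j\cptwo,\qquad \Sigma_n=\Sigma_{n+j}-E_1-\dots-E_j,
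\end{equation}
where the $E_i$ are the exceptional classes. For $i\neq i'$, the cores of the $i$th and $i'$th handles and an annulus between their attaching circles form a sphere
\[S_{ii'}\subset W_{n+1}\cup\dots\cup W_{n+j}\]
of self-intersection $-2$, in the class $E_i-E_{i'}$.

By \ref{i:functor}, the map induced by $X_n$ is odd, while those induced by $W_{n+1}$ and by the $2$-handle cobordism $S^3_{n+1}(K)\to S^3$ are even. We set
\[H_n=H_n(K)=I^\#_{\mathrm{odd}}(S^3_n(K);R),\]
and define elements and maps
\begin{align*}
a_n&=I^\#(X_n)(\one)\in H_n, & F&=I^\#(W_{n+1}):H_n\to H_{n+1},\\
b_n&=I^\#(X_n,\Sigma_n)(\one)\in H_n, & G&=I^\#(W_{n+1}\cup W_{n+2},S_{12}):H_n\to H_{n+2}.
\end{align*}
Cobordisms like the one defining $G$ also appear in the distance-two surgery triangles of \cite{cdx,bhat,ly-dim}.

Apply \ref{i:triangle} to the triad $(S^3,S^3_n(K),S^3_{n+1}(K))$, with the extra curve placed in $S^3$. The surface in $X_n$ is then the core of the $2$-handle, which we cap off with a Seifert surface, and the surface in $W_{n+1}$ is empty; see \cite[\S3]{ly-dim}. Since $I^\#(S^3)$ has no odd part, we obtain an exact sequence
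\begin{equation}\label{eq:exact}
R\xrightarrow{\ b_n\ }H_n\xrightarrow{\ F\ }H_{n+1}\to0.
\end{equation}

For $s\equiv n\pmod2$, we define
\[z_{n,s}=z_{n,s}(K)=I^\#(X_n;t)(\one)\in H_n\otimes\C,\qquad\text{where }t(\Sigma_n)=s.\]
All but finitely many of these vanish, and $a_n=\sum_sz_{n,s}$ in $H_n\otimes\C$. In particular, $z_{0,s}$ is the component of $a_0$ in the $s$-eigenspace of $\mu(\Sigma_0)$.

\begin{lemma}\label{lem:formulas}
The signs of $F$ and $G$ can be chosen so that
\begin{align*}
F(z_{n,s})&=\tfrac12(z_{n+1,s-1}+z_{n+1,s+1}),\\
G(z_{n,s})&=\tfrac14(z_{n+2,s-2}-2z_{n+2,s}+z_{n+2,s+2})
\end{align*}
for all $n\geq0$ and all $s$. Hence the map $T=F^2-G:H_n\to H_{n+2}$ satisfies $T(z_{n,s})=z_{n+2,s}$.
\end{lemma}

\begin{proof}
We apply Theorem~\ref{thm:decomp} to \eqref{eq:slide}. Each left side is a sum over those $t$ with $t(\Sigma_n)=s$ and $t(E_i)=\epsilon_i\in\{\pm1\}$. For $F$, such a $t$ contributes $\frac12z_{n+1,s+\epsilon_1}$. For $G$ it contributes $\frac14z_{n+2,s+\epsilon_1+\epsilon_2}$ times the sign
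\[(-1)^{(t(S_{12})+S_{12}\cdot S_{12})/2}=(-1)^{(\epsilon_1-\epsilon_2-2)/2}=-\epsilon_1\epsilon_2.\qedhere\]
\end{proof}

\subsection{The span of the relative invariants}
Let $\cS_n\subset H_n\otimes\C$ be the span of the $z_{n,s}$. The next proposition is due to Baldwin and Sivek; see \cite[\S7]{bs-lspace} and \cite[Theorem~3.6 and Remark~3.7]{bs-traces}.

\begin{proposition}\label{prop:span}
For all $n\geq0$, the map $F$ induces an isomorphism
\[(H_n\otimes\C)/\cS_n\to(H_{n+1}\otimes\C)/\cS_{n+1}.\]
A nontrivial knot is an instanton L-space knot if and only if these quotients vanish.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:formulas} gives $F(\cS_n)\subset\cS_{n+1}$, and equality holds because
\[z_{n+1,s}=2F(z_{n,s-1}-z_{n,s-3}+z_{n,s-5}-\cdots).\]
By \eqref{eq:exact} the map $F$ is onto, with kernel spanned by $b_n$, and $b_n\in\cS_n$ by Theorem~\ref{thm:decomp}(5). This proves the first claim. If $K$ is nontrivial and $n\geq2g(K)-1$, then $\cS_n=0$ by Theorem~\ref{thm:decomp}(2). The quotient is then the odd part of $I^\#(S^3_n(K);\C)$, so Theorem~\ref{thm:bs-lspace} gives the second claim.
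\end{proof}

\begin{corollary}\label{cor:basis}
Let $K$ be an instanton L-space knot of genus $k+1\geq2$. Then $z_{2k,s}=0$ for $s\neq0$, and $\theta_K=z_{2k,0}$ is a basis of $H_{2k}\otimes\C$. The elements $z_{0,s}$ with $s$ even and $|s|\leq2k$ are a basis of $H_0\otimes\C$.
\end{corollary}

\begin{proof}
The vanishing is Theorem~\ref{thm:decomp}(2). Thus $\theta_K=a_{2k}$ spans $\cS_{2k}=H_{2k}\otimes\C$, which is nonzero by Theorem~\ref{thm:bs-lspace}. The $z_{0,s}$ span $H_0\otimes\C$, lie in distinct eigenspaces, and vanish for $|s|>2k$ by \ref{i:eigen}. The others are nonzero because $F^{2k}(z_{0,s})=4^{-k}\binom{2k}{k+s/2}\theta_K$.
\end{proof}

\begin{lemma}\label{lem:symmetry}
For any knot, $z_{0,s}=0$ if and only if $z_{0,-s}=0$.
\end{lemma}

\begin{proof}
The space $H_0\otimes\C$ is the sum of two $\Z/4\Z$-graded pieces. One of them contains $a_0$, and $\mu(\Sigma_0)$ interchanges the two. The involution which is $+1$ on the first piece and $-1$ on the second fixes $a_0$ and anticommutes with $\mu(\Sigma_0)$, so it sends $z_{0,s}$ to $z_{0,-s}$.
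\end{proof}

\section{Traces and 2-torsion}\label{sec:torsion}

In this section we prove Theorem~\ref{thm:primitive}. We will show that the coefficient of $z_{0,0}$ is integral on $H_0$, and then use the map $T$ to transfer this fact to $H_{2g-2}$. Both steps take place in the submodules
\[N^j_n(K)=\ker\big(F^j:H_n(K)\to H_{n+j}(K)\big),\qquad N_n(K)=\bigcup_{j\geq0}N_n^j(K),\]
which are defined for any knot.

\begin{lemma}\label{lem:onto}
Let $K$ and $K'$ be knots, and let $e\geq0$. Suppose that $\phi:H_n(K)\to H_{n+e}(K')$ are homomorphisms, defined for all $n\geq0$, such that $\phi F=\pm F\phi$ and $\phi(b_n(K))=\pm b_{n+e}(K')$. Then $\phi(N^j_n(K))=N^j_{n+e}(K')$ for all $n,j\geq0$.
\end{lemma}

\begin{proof}
The inclusion $\subset$ is clear. We prove the other one by induction on $j$, the case $j=0$ being trivial. If $y\in N^{j+1}_{n+e}(K')$, then by hypothesis $Fy=\phi(x')$ for some $x'\in N^j_{n+1}(K)$. Since $F$ is onto, we have $x'=Fx$ with $x\in N^{j+1}_n(K)$. Then one of $y\pm\phi(x)$ lies in $\ker F$. By \eqref{eq:exact} this kernel is $\phi(Rb_n(K))$, and $b_n(K)\in N^1_n(K)$, so $y\in\phi(N_n^{j+1}(K))$.
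\end{proof}

\begin{proposition}\label{prop:T-onto}
For any knot and any $n\geq0$, we have $T(N_n)=N_{n+2}$.
\end{proposition}

\begin{proof}
We first check that $G$ satisfies the hypotheses of Lemma~\ref{lem:onto}. The maps $FG$ and $GF$ are induced by the cobordism $W_{n+1}\cup W_{n+2}\cup W_{n+3}$, equipped with the surfaces $S_{12}$ and $S_{23}$ respectively. The Dehn twist along $S_{13}$ is a diffeomorphism supported in the interior of this cobordism, which acts on homology by the reflection in $S_{13}$. It therefore takes the class of $S_{12}$ to that of $-S_{23}$, and so $FG=\pm GF$ by \ref{i:functor}. Next, in \eqref{eq:slide} we have $\Sigma_n+S_{12}\equiv\Sigma_{n+2}\pmod2$. Thus \ref{i:functor} and \ref{i:blowup} give
\[G(b_n)=\pm I^\#(X_{n+2}\,\#\,2\cptwo,\Sigma_{n+2})(\one)=\pm b_{n+2}.\]

It follows that $G(N^j_n)=N^j_{n+2}$ for all $j$, while $F^2(N^j_n)\subset N^{j-1}_{n+2}$ for $j\geq1$. So given $y\in N^j_{n+2}$, we can choose $x\in N^j_n$ with $Gx=-y$, and then $y-Tx=-F^2x$ lies in $N^{j-1}_{n+2}$. By induction on $j$ we conclude that $T(N^j_n)=N^j_{n+2}$.
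\end{proof}

\begin{proposition}\label{prop:center-integral}
For any knot $K$, the image in $H_0\otimes\C$ of any $\xi\in N_0(K)$ can be written as $\sum_su(s)z_{0,s}$ with $u(0)\in R$.
\end{proposition}

\begin{proof}
Take a diagram of $K$, and make all of its crossings positive to obtain a knot $K^+$. Both $K$ and the unknot $U$ are obtained from $K^+$ by changing positive crossings to negative ones. For $L\in\{K,U\}$, we attach $(-1)$-framed $2$-handles along the corresponding crossing circles to get cobordisms
\[V^L_n:S^3_n(K^+)\to S^3_n(L).\]
These induce maps of even degree. The crossing circles have linking number zero with $K^+$, so $X_n(K^+)\cup V^L_n$ is a blow-up of $X_n(L)$ in which the two classes $\Sigma_n$ agree. By \ref{i:blowup}, the map $I^\#(V_n^L)$ sends $a_n(K^+)$ to $\pm a_n(L)$ and $b_n(K^+)$ to $\pm b_n(L)$. It commutes with $F$ up to sign, because disjoint handles can be attached in either order. When $n=0$ it also intertwines the operators $\mu(\Sigma_0)$, so it sends $z_{0,s}(K^+)$ to $\pm z_{0,s}(L)$ with a sign that does not depend on $s$.

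By Lemma~\ref{lem:onto}, we have $\xi=\pm I^\#(V^K_0)(\xi^+)$ for some $\xi^+\in N_0(K^+)$. Proposition~\ref{prop:span} shows that over $\C$ we can write $\xi^+=\sum_su(s)z_{0,s}(K^+)$. With the appropriate sign, it follows that $\xi=\sum_su(s)z_{0,s}(K)$.

We have $z_{0,s}(U)=0$ for $s\neq0$ by \ref{i:eigen}, since a torus generates $H_2(S^1\times S^2)$. Hence $I^\#(V_0^U)(\xi^+)=\pm u(0)a_0(U)$ over $\C$. Attaching a $3$-handle to $X_0(U)$ produces $S^3\times I$, so the $3$-handle map sends this element to $\pm u(0)\one$. All of these maps are defined over $R$, and therefore $u(0)\in R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primitive}]
We first reduce to the case where $r$ is an integer. By \cite[Theorem~1.1 and Remark~1.2]{ly-dim}, there are integers $\rho$ and $\nu$ with $\rho\geq|\nu|$ such that
\[\dim I^\#(S^3_{p/q}(K);\F)=q\rho+|p-q\nu|\]
for all coprime $p$ and $q\geq1$ with $p/q\neq\nu$. If \eqref{eq:hyp} holds for a non-integral $r>0$, then $\rho=\nu$, and so it also holds for every integer greater than $\nu$.

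So let $r$ be a positive integer. Comparing \eqref{eq:hyp} with the Euler characteristic shows that $I^\#(S^3_r(K);\F)$ has no odd part. Then $H_r/2H_r=0$ by the universal coefficient theorem, and $H_r=0$ because it is a finitely generated $R$-module. Thus $K$ is an instanton L-space knot. Moreover, $F$ is onto, so $H_n=0$ for all $n\geq r$ and $H_n=N_n$ for all $n\geq0$.

Write $g(K)=k+1$. By Proposition~\ref{prop:T-onto}, every element of $H_{2k}$ is $T^k\xi$ for some $\xi\in N_0$. We write $\xi$ as in Proposition~\ref{prop:center-integral}, and then Lemma~\ref{lem:formulas} and Corollary~\ref{cor:basis} give
\[T^k\xi=\sum_su(s)z_{2k,s}=u(0)\,\theta_K\]
in $H_{2k}\otimes\C$, with $u(0)\in R$. The nonzero class $\theta_K$ therefore generates $H_{2k}$ modulo torsion, so it is not divisible by $2$ there.
\end{proof}

\section{Traces and cork twists}\label{sec:corks}

Throughout this section we fix an identification $Y=S^3_0(K)\cong S^3_0(J)$, and orient $J$ so that the two classes $\Sigma_0$ agree. All Floer groups have coefficients in $\C$. Our goal is the following.

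\begin{theorem}\label{thm:center}
If $K$ is an instanton L-space knot of genus at least $2$, then $z_{0,0}(J)=\pm z_{0,0}(K)$.
\end{theorem}

In Heegaard Floer homology one would prove this with $\mathit{HF}^-$, where it is well known that a cork twist changes a relative invariant by a $U$-torsion class. As a substitute for $\mathit{HF}^-$, we replace the $T^3$ in the definition of $I^\#$ by a sequence of manifolds $A_m$. Their Floer homology grows quadratically in $m$, while the effect of a cork twist grows at most linearly.

\subsection{Finding a cork}
We use the cork theorem of Curtis--Freedman--Hsiang--Stong \cite{cfhs} and Matveyev \cite{matveyev} in the following form. Suppose that $X$ and $X'$ are simply connected $4$-manifolds which are h-cobordant rel boundary. Then there are contractible submanifolds $C\subset X$ and $C'\subset X'$ in their interiors, and a diffeomorphism between the complements extending the given identification of $\partial X$ with $\partial X'$, such that
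\[C\cup-C\cong C'\cup-C\cong S^4.\]
For the last assertion see \cite{matveyev} or the addenda in \cite{kirby}. These sources discuss closed manifolds, but the construction takes place in the interior of the h-cobordism. The relative version is recorded in \cite{melvin-schwartz} and \cite[Theorem~2.4]{ladu}.

\begin{proposition}\label{prop:cork}
There are an integer homology sphere $Z$ and cobordisms $C,C':S^3\to Z$, $\bar C:Z\to S^3$ and $V:Z\to Y$ such that
\[C\cup V\cong X_0(K)\#\cptwo,\qquad C'\cup V\cong X_0(J)\#\cptwo\]
rel $Y$, and such that $C\cup\bar C\cong C'\cup\bar C\cong S^3\times I$.
\end{proposition}

\begin{proof}
Let $X$ and $X'$ be the blow-ups of the $0$-traces of $K$ and $J$, with no balls removed. It suffices to show that they are h-cobordant rel boundary, since we can then apply the cork theorem and puncture $C$, $C'$ and $\bar C=-C$.

The closed manifold $D=X\cup_Y-X'$ is simply connected. By Mayer--Vietoris, $H_2(D)$ has a basis $\Sigma_0,S,E,E'$. Here $E\subset X$ and $E'\subset-X'$ are the exceptional spheres, of squares $-1$ and $+1$, and $S$ is orthogonal to both and satisfies $S\cdot\Sigma_0=1$. After adding a multiple of $\Sigma_0$ to $S$, we have $S\cdot S=\epsilon\in\{0,1\}$. The intersection form vanishes on
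\[\Lambda=\langle\,S+\epsilon E,\ E+E'+\epsilon\Sigma_0\,\rangle,\]
and $\Lambda$ is complementary to both $H_2(X)=\langle\Sigma_0,E\rangle$ and $H_2(X')=\langle\Sigma_0,E'\rangle$.

Extending a basis of $\Lambda$ by a suitable dual basis, we get an isometry from $H_2(D)$ to the homology of a connected sum of two $S^2$-bundles over $S^2$, which takes $\Lambda$ to the span of the fibers. Every isometry between the intersection forms of closed simply connected $4$-manifolds is realized by an h-cobordism \cite{wall,kreck}. We cap this h-cobordism off with a boundary sum of two $D^3$-bundles over $S^2$. The result is a $5$-manifold $P\simeq S^2\vee S^2$ with $\partial P=D$ and $H_2(P)=H_2(D)/\Lambda$. The inclusions of $X$ and $X'$ into $P$ are homology isomorphisms of simply connected spaces, so $P$ is the desired h-cobordism.
\end{proof}

\subsection{Connected sums with admissible pairs}
Given an admissible pair $A=(A,w)$ and a closed $3$-manifold $M$ with a multicurve $\lambda$, let
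\[I_A(M,\lambda)\subset I_*(M\#A)_{\lambda+w}\]
be the $2$-eigenspace of $\mu(\pt)$. Thus $I_{T^3}=I^\#$. A cobordism $M\to M'$ with a framed arc induces a map $I_A(M)\to I_A(M')$, and a $2$-handle cobordism $A\to A'$ induces a map $I_A(M)\to I_{A'}(M)$. Maps of these two kinds commute up to sign, since both composites come from the same cobordism. The mod $2$ degree of a map of the first kind does not depend on $A$. That of a map of the second kind does not depend on $M$, and such a map commutes with $\mu(\Sigma)$ for $\Sigma\subset M$.

Suppose that $A$ is a torus bundle over the circle and that $w$ is odd on the fiber. Changing the monodromy by a Dehn twist gives a triad whose third member contains a sphere on which $w$ is odd. That member has no flat connections, even after a connected sum with $M$, so \ref{i:triangle} gives an isomorphism of the second kind between the other two. Dehn twists generate $SL_2(\Z)$, and all nonzero classes in $H_1(T^3;\F)$ are related by diffeomorphisms. We therefore obtain isomorphisms
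\begin{equation}\label{eq:torus-bundle}
I_A(M)\cong I^\#(M)
\end{equation}
which are homogeneous of a degree independent of $M$, commute with $\mu(\Sigma)$, and commute up to sign with maps of the first kind.

\begin{definition}
A torus bundle with $w$ odd on the fiber \emph{has length $1$}. If admissible pairs $A$, $A'$, $A''$ form a triad as in \ref{i:triangle}, and $A'$ and $A''$ have lengths $\ell'$ and $\ell''$, then $A$ \emph{has length $\ell'+\ell''$}. A pair $A$ of length $\ell$ is \emph{perfect} if $I_A(S^3)$ has dimension $\ell$ and is supported in a single mod $2$ grading.
\end{definition}

By \eqref{eq:torus-bundle} and exactness, we have $\dim I_A(S^3)\leq\ell$ whenever $A$ has length $\ell$. So if $A$ is perfect and is built from $A'$ and $A''$, then after possibly exchanging these two, the exact triangle becomes a short exact sequence
\begin{equation}\label{eq:ses}
0\to I_{A'}(S^3)\to I_A(S^3)\to I_{A''}(S^3)\to0,
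\end{equation}
and $A'$ and $A''$ are perfect as well.

For $m\geq1$, let $A_m$ be the manifold $S^3_0(T_{2,2m+1})$, with $w$ a meridian.

\begin{lemma}\label{lem:perfect}
The pair $A_m$ is perfect of length $\ell_m=m(m+1)/2$.
\end{lemma}

\begin{proof}
Say that a pair $(B,w)$ has \emph{type $p$} if $w$ is odd on a torus in $B$, and cutting along this torus gives a Seifert fibered space over the annulus with at most one singular fiber, of multiplicity $p\geq1$. We claim that such a pair has length $p$. If $p=1$, it is a torus bundle. If $p\geq2$, then the meridian of the singular fiber is the Farey sum of two slopes whose distances $p'$ and $p''$ from the regular fiber are positive, with $p'+p''=p$. This gives a triad whose other members have types $p'$ and $p''$, and the claim follows by induction.

The pair $A_1$ is a torus bundle. For $m\geq2$, surgeries on a crossing circle give a triad $(A_m,A_{m-1},B_m)$, where $B_m$ is the $0$-surgery on this circle, and in $B_m$ we add the core of the surgery to $w$. The crossing circle bounds a genus-one surface in the knot complement, which caps off to a torus in $B_m$ meeting the core once. Cutting $B_m$ along this torus gives the exterior of the oriented resolution $T_{2,2m}$, as in \cite{km-alexander}. Hence $B_m$ has type $m$, and $A_m$ has length $1+2+\dots+m=\ell_m$.

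On the other hand, the Euler characteristic of $I_*(A_m)_w$ is, up to sign, twice the Casson invariant of $S^3_1(T_{2,2m+1})$ \cite{floer}. This equals $\Delta''_{T_{2,2m+1}}(1)=m(m+1)$. Then \ref{i:eigen} gives $|\chi(I_{A_m}(S^3))|=\ell_m$, so $A_m$ is perfect.
\end{proof}

\begin{lemma}\label{lem:linear}
For any fixed admissible pair $(B,\lambda)$, we have $\dim I_{A_m}(B,\lambda)=O(m)$.
\end{lemma}

\begin{proof}
Consider the operator $\mu(\pt)^2-4$ on $I_*(B\#A_m)_{\lambda+w}$. By \cite[Theorem~9]{froyshov}, its $N$th power vanishes for some $N$ depending only on the genus of a surface in $B$ on which $\lambda$ is odd. By Scaduto's computation of framed instanton homology for admissible pairs \cite[\S\S1, 9]{scaduto}, its kernel has the same dimension as $I^\#(B\#A_m,\lambda+w)$. The K\"unneth formula for $I^\#$ \cite[\S7]{scaduto} therefore gives
\[\dim I_{A_m}(B,\lambda)\leq N\cdot\dim I^\#(B,\lambda)\cdot\dim I^\#(A_m,w).\]
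Finally, $(4m+1)$-surgery on $T_{2,2m+1}$ is a lens space \cite{moser}, whose framed instanton homology has dimension $4m+1$. We reach it from $(A_m,w)$ by $4m+1$ exact triangles with third term $I^\#(S^3)$, so $\dim I^\#(A_m,w)\leq8m+2$.
\end{proof}

\subsection{Comparing the two traces}
Let $A$ be perfect, with $I_A(S^3)$ supported in grading $e$. For a knot $L$, we let
\[Q_A(L)\subset I_A(S^3_0(L))\]
be the part of the $0$-eigenspace of $\mu(\Sigma_0)$ in grading $e+1$. The traces $X_0(K)$ and $X_0(J)$ induce maps of odd degree from $I_A(S^3)$ to $I_A(Y)$. Projecting to the $0$-eigenspace, we get maps
\[\Phi_A,\Phi'_A:I_A(S^3)\to Q_A(K).\]

\begin{lemma}\label{lem:surjective}
Let $K$ be as in Theorem~\ref{thm:center}, and suppose that $z_{0,0}(J)\neq\pm z_{0,0}(K)$. Then $\Phi'_A+\Phi_A$ and $\Phi'_A-\Phi_A$ are both surjective for every perfect $A$.
\end{lemma}

\begin{proof}
We induct on the length. If $A=T^3$, then $Q_A(K)$ is one-dimensional by Corollary~\ref{cor:basis}, and the two maps send $\one$ to the nonzero elements $z_{0,0}(J)\pm z_{0,0}(K)$. The case of any other torus bundle follows from \eqref{eq:torus-bundle}.

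Otherwise we have the sequence \eqref{eq:ses}. Its two maps are nonzero, so each carries the grading that supports its domain to the grading that supports its target. The corresponding maps for $Y$ have the same degrees and commute with $\mu(\Sigma_0)$. They therefore restrict to the bottom row of the diagram
\[\begin{CD}
I_{A'}(S^3)@>>>I_A(S^3)@>>>I_{A''}(S^3)\\
@V{\Phi'_{A'}\pm\Phi_{A'}}VV @V{\Phi'_A\pm\Phi_A}VV @V{\Phi'_{A''}\pm\Phi_{A''}}VV\\
Q_{A'}(K)@>>>Q_A(K)@>>>Q_{A''}(K),
\end{CD}\]
and this row is exact in the middle. For either choice of sign in the middle column, there are choices in the outer columns which make both squares commute up to sign. The outer columns are surjective by induction, and so is the top right map. A diagram chase now shows that the middle column is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
If the theorem is false, then by Lemmas~\ref{lem:perfect} and \ref{lem:surjective} both of the maps $\Phi'_{A_m}\pm\Phi_{A_m}$ have rank $\dim Q_{A_m}(K)$ for all $m$. We will show that this dimension is at least $\ell_m-O(m)$, while one of the two maps has rank $O(m)$. This is a contradiction for large $m$.

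Both estimates come from the following observation. Suppose that $M'$ is obtained from $M$ by $-1$-surgery on a nullhomologous knot. The third member of the associated triad is the $0$-surgery, which becomes admissible when equipped with the core of the surgery. So \ref{i:triangle} and Lemma~\ref{lem:linear} give a map
\begin{equation}\label{eq:almost-iso}
I_{A_m}(M)\to I_{A_m}(M')
\end{equation}
of even degree, whose kernel and cokernel have dimension $O(m)$.

A crossing change in a knot $L$ alters $S^3_0(L)$ by such a surgery or its inverse. In this case \eqref{eq:almost-iso} commutes with $\mu(\Sigma_0)$, so it changes $\dim Q_{A_m}(L)$ by $O(m)$. For the unknot $U$, the map induced by $X_0(U)$ is injective, because the $3$-handle map is a left inverse up to sign. Its image lies in $Q_{A_m}(U)$ by \ref{i:eigen}. Choosing an unknotting sequence for $K$, we conclude that
\[\dim Q_{A_m}(K)\geq\dim Q_{A_m}(U)-O(m)\geq\ell_m-O(m).\]

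Now take $Z$, $C$, $C'$, $\bar C$ and $V$ from Proposition~\ref{prop:cork}, and use a subscript $*$ for the induced maps on $I_{A_m}$. Every homology sphere is obtained from $S^3$ by a sequence of $\pm1$-surgeries on knots in homology spheres, so \eqref{eq:almost-iso} shows that
\[\dim I_{A_m}(Z)=\ell_m+O(m).\]
The composites $\bar C_*C_*$ and $\bar C_*C'_*$ are both $\pm\mathrm{id}$. Hence $\bar C_*$ is onto, so its kernel has dimension $O(m)$, and one of $C'_*\pm C_*$ takes values in this kernel. By \ref{i:blowup}, composing that map with $V_*$ and projecting to the $0$-eigenspace gives one of $\Phi'_{A_m}\pm\Phi_{A_m}$, up to sign. This map therefore has rank $O(m)$, as claimed.
\end{proof}

\section{Zero-surgeries on L-space knots}\label{sec:proofs}

We now combine the previous sections to prove the remaining theorems from the introduction.

\subsection{Detecting L-space knots}
The integrality argument is contained in the next proposition.

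\begin{proposition}\label{prop:instanton}
Let $K$ be an instanton L-space knot of genus $k+1\geq2$, and suppose that $\theta_K$ is not divisible by $2$ modulo torsion. If $S^3_0(J)\cong S^3_0(K)$, then $J$ is an instanton L-space knot of the same genus.
\end{proposition}

\begin{proof}
The genera agree by \cite{gabai}. We identify $H_0(J)$ with $H_0=H_0(K)$, and let $F$, $G$ and $T$ be the maps associated to $K$. By Corollary~\ref{cor:basis}, there are $u(s)\in\C$, for even $s$ with $|s|\leq2k$, such that
\[z_{0,s}(J)=u(s)\,z_{0,s}(K),\qquad a_0(J)=\sum_su(s)\,z_{0,s}(K).\]
Theorem~\ref{thm:center} says that $u(0)=\pm1$.

Fix $j$ with $1\leq j\leq k$. Let $x$ be a formal variable, and set $\alpha=\frac12(x+x^{-1})$ and $\delta=\frac12(x-x^{-1})$. If we think of $x$ as raising the index $s$ by one, then Lemma~\ref{lem:formulas} says that $F^2$ and $G$ act on the elements $z_{n,s}(K)$ as $\alpha^2$ and $\delta^2$. Since $x^{\pm1}=\alpha\pm\delta$, we have
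\[\tfrac14\big(x^{-2j}-2+x^{2j}\big)=\left(\frac{x^j-x^{-j}}{2}\right)^2=\Bigg(\sum_{i\text{ odd}}\binom ji\alpha^{j-i}\delta^i\Bigg)^2.\]
The right side is a homogeneous polynomial of degree $j$ in $\alpha^2$ and $\delta^2$, with integer coefficients. Substituting $F^2$ and $G$, composed in any order, gives a homomorphism $P_j:H_0\to H_{2j}$ which is defined over $R$ and satisfies
\[P_j(z_{0,s}(K))=\tfrac14\big(z_{2j,s-2j}(K)-2z_{2j,s}(K)+z_{2j,s+2j}(K)\big).\]
By Lemma~\ref{lem:formulas} and Corollary~\ref{cor:basis}, it follows that
\[T^{k-j}P_j(a_0(J))=\tfrac14\big(u(2j)-2u(0)+u(-2j)\big)\,\theta_K\]
in $H_{2k}\otimes\C$. The left side comes from $H_{2k}$. Modulo torsion this is a free $R$-module of rank one, which by hypothesis is generated by $\theta_K$. Therefore
\[\tfrac14\big(u(2j)-2u(0)+u(-2j)\big)\in R.\]
Since $u(0)=\pm1$ and $\frac12\notin R$, at least one of $u(\pm2j)$ is nonzero. Lemma~\ref{lem:symmetry}, applied to $J$, shows that both are.

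Thus every $u(s)$ is nonzero, so the elements $z_{0,s}(J)$ span $H_0\otimes\C$. Proposition~\ref{prop:span} now says that $J$ is an instanton L-space knot.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that $S^3_0(J)\cong S^3_0(K)$, and let $g=g(K)$. By Proposition~\ref{prop:instanton} and Theorem~\ref{thm:bs-lspace}, both $J$ and $K$ are strongly quasipositive of genus $g$. They therefore have $\tau=g$ \cite{livingston}, and hence $\nu=g$, because $\tau\leq\nu\leq g$.

For any knot $L$ with $\nu(L)=g\geq1$, there is an integer $\hat r_0(L)$ such that
\[\dim\hfhat(S^3_n(L))=\hat r_0(L)+|n-(2g-1)|\]
for all integers $n\neq0$; see \cite[Proposition~4.2 and Lemma~4.4]{bs-traces}. The values at $n=-1$ and $n=1$ differ by two, and by the surgery exact triangle each is within one of $\dim\hfhat(S^3_0(L))$. So the formula holds at $n=0$ as well, and we conclude that $\hat r_0(J)=\hat r_0(K)$.

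The integer surgeries on $J$ and $K$ thus have Heegaard Floer homologies of the same dimensions, so $J$ is an L-space knot. Two L-space knots with the same $0$-surgery are equal by \cite[Theorem~1.4]{bs-traces}, and hence $J=K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An L-space knot of genus at most one is the unknot or the right-handed trefoil \cite{ghiggini}, and Gabai \cite{gabai} proved the theorem for these. In higher genus, we combine Theorems~\ref{thm:criterion} and \ref{thm:primitive}.
\end{proof}

\subsection{Formal L-spaces}
Following Greene and Levine \cite{greene-levine}, the \emph{formal L-spaces} are the smallest class of rational homology spheres which contains $S^3$, and which contains $M$ whenever $M$ lies in a triad with formal L-spaces $M'$ and $M''$ such that
\[|H_1(M)|=|H_1(M')|+|H_1(M'')|.\]
This class is closed under orientation reversal. It contains the branched double covers of quasi-alternating links \cite{osz-double}, and in particular all lens spaces.

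\begin{corollary}\label{cor:formal}
If $S^3_r(K)$ is a formal L-space for some $r\in\mathbb{Q}$, then $0$ is a characterizing slope for $K$.
\end{corollary}

\begin{proof}
We have $r\neq0$, and since the conclusion is unchanged by mirroring, we may assume that $r>0$. Induction with the surgery exact triangles shows that for any formal L-space $M$ and any multicurve $\lambda$, both $\hfhat(M)$ and $I^\#(M,\lambda;\F)$ have dimension at most $|H_1(M)|$. The Euler characteristic gives equality for $\hfhat(M)$ and $I^\#(M;\F)$, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Torus knots have lens space surgeries \cite{moser}, so Corollary~\ref{cor:formal} covers every case except that of algebraic knots. Such a knot is the last term of a sequence $K_1,\dots,K_l$, in which $K_1=T_{p_1,q_1}$ is a positive torus knot, and $K_{i+1}$ is the $(p_{i+1},q_{i+1})$-cable of $K_i$, with winding number $q_{i+1}$ and $p_{i+1}/q_{i+1}>p_iq_i$ \cite{eisenbud-neumann}.

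We claim that $p_iq_i$-surgery on $K_i$ is a formal L-space for each $i$. By \cite[Corollary~7.3]{gordon} and \cite{moser}, it is the connected sum of a lens space with $S^3_{p_i/q_i}(K_{i-1})$, where $K_0$ is the unknot. The connected sum of a formal L-space with a lens space is formal, by induction on the triads that build the lens space. Moreover, if a positive integer surgery on a knot is formal then so is every larger rational surgery, since each larger slope is obtained from that integer and $\infty$ by repeated Farey sums. The claim follows by induction on $i$, and then Corollary~\ref{cor:formal} completes the proof.
\end{proof}

\end{document}
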